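\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DCF}{\mathrm{DCF}_0}
\DeclareMathOperator{\Hom}{Hom}

\title{Differentially Closed Fields and the Pigeonhole Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Ax--Grothendieck theorem for differentially closed fields of characteristic $0$: every injective definable map from a definable set to itself is surjective. The Grothendieck ring of such a field is therefore partially ordered, and we show that the classes of the field and of its constants are algebraically independent in it. The proof reduces modulo $p$ and measures sets of separable points by a polynomial built from Chow groups. It uses the recently released resolution of singularities in positive characteristic.
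\end{abstract}

\section{Introduction}

Algebraic varieties share many properties with finite sets. The best known instance is the theorem of Ax \cite{Ax} and Grothendieck \cite[10.4.11]{EGA}, that an injective endomorphism of a variety over an algebraically closed field is surjective. Its proof is a reduction to finite fields and applies to all definable maps. Kraj\'{\i}\v{c}ek and Scanlon \cite{KS} studied this property in arbitrary structures. A structure satisfies the \emph{pigeonhole principle} if no definable set is in definable bijection with a proper subset of itself. The principle fails in real closed fields, as a translation of a half-line shows. It also fails in $\Q_p$, whose Grothendieck ring is even trivial \cite{CH}.

Among fields with an operator, the case of a generic automorphism is understood. By Hrushovski's theorem \cite{Hru}, the theory ACFA is the limit theory of algebraically closed fields with a power of the Frobenius map. In each of these the automorphism is a polynomial, so ACFA inherits the pigeonhole principle from Ax's theorem. Nothing similar is available for a derivation, since every derivation of a perfect field of positive characteristic is zero. To our knowledge, it has remained open whether Ax's theorem holds in differentially closed fields. We refer to \cite{KS} and to the survey \cite{Sca} for background on this question.

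In this paper we answer it positively. Let $\U$ be an ordinary differentially closed field of characteristic $0$. We show that every injective definable map from a definable set to itself is surjective, see Theorem \ref{thm-main}. There is no restriction on the rank of the set and no continuity assumption on the map. It follows that no non-empty definable set has class $0$ in the Grothendieck ring $K_0(\U)$. We also show that the classes of $\U$ and of its field of constants generate a polynomial ring in two variables, see Theorem \ref{thm-indep}. As a by-product we obtain a version of Ax's theorem for separably closed fields, see Corollary \ref{cor-scf}.

The proof passes to a differential field $K$ of characteristic $p$ which is finite over $k=K^p$. In coordinates over $k$, differential formulas become ring formulas. The translation is faithful only at points which are separable over $k$, so counting points over finite fields does not give an invariant, see Example \ref{ex}. We need a way to measure $k$-varieties which ignores their inseparable points, and we construct one in Theorem \ref{thm-beta}.

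The model for this construction is the virtual Poincar\'e polynomial of McCrory and Parusi\'nski \cite{MP}, which measures real varieties and ignores their complex points. In place of homology modulo $2$ we use Chow groups modulo numerical equivalence with coefficients in $\F_p$. These groups, and the idea of discarding varieties all of whose points have degree divisible by $p$, are central to Vishik's isotropic motives \cite{Vis}. Additivity comes from the descent argument of Gillet and Soul\'e \cite{GS}, which we adapt to regular varieties that need not be smooth. Other invariants of varieties at the characteristic, such as Hodge numbers, were recently made additive under a resolution hypothesis by Annala, Satriano and Sundbo \cite{ASS}.

One of our inputs is very recent. We use resolution of singularities over $\overline{\F}_p$ in all dimensions, in the weak form of Fact \ref{fact-res}. A proof was released in 2026 as a Lean formalization \cite{Res}. We use it as a black box and have not rechecked it. A reader who does not wish to rely on it should read our theorems as conditional on Fact \ref{fact-res}. Resolution in characteristic large compared with the dimension \cite{PS} would not suffice, because the dimensions of our varieties grow with $p$.

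The paper has three further sections. Section \ref{sec2} is purely geometric and constructs the counting polynomial. Section \ref{sec3} applies it to quantifier-free definable sets in differential fields of positive characteristic. Section \ref{sec4} transfers the result to characteristic $0$ and ends with some questions.

\medskip
\noindent\emph{Notations:} A differential field has one derivation $\partial$, unless we say otherwise. Definable means definable with parameters in the language of differential rings. We write $k^s$ for the separable closure of a field $k$. The theory of differentially closed fields of characteristic $0$ is denoted by $\DCF$.

\section{Counting points of degree prime to $p$}\label{sec2}

Throughout this section $\kappa=\overline{\F}_p$, and $k$ is a finitely generated extension of $\kappa$. A \emph{variety} is a separated $k$-scheme of finite type, possibly reducible or non-reduced. Products without a subscript are taken over $k$.

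\begin{definition}
A variety is \emph{isotropic} if it has a closed point whose degree over $k$ is prime to $p$. Otherwise it is \emph{anisotropic}.
\end{definition}

A variety without $k^s$-points is anisotropic, since all its closed points are inseparable. Our goal is the following.

\begin{theorem}\label{thm-beta}
To each variety $V$ one can attach a polynomial $\beta(V)\in\Z[u]$, depending only on the isomorphism class of $V_{\rm red}$, such that:
\begin{enumerate}
\item $\beta(V)=\beta(Z)+\beta(V\setminus Z)$ for every closed $Z\subseteq V$;
\item if $V$ is anisotropic, then $\beta(V)=0$;
\item if $V$ is isotropic, then $\beta(V)\neq0$ and its leading coefficient is positive;
\item $\beta(\A^n_k)=u^n$.
\end{enumerate}
\end{theorem}

We first define $\beta$ for regular proper varieties and then extend it by descent. We start with the results we need to quote.

\begin{fact}\label{fact-res}
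(\cite{Res}, Theorem J(iii) of the project overview; see also the statement in \cite{CMI}.) Every integral separated scheme of finite type over $\kappa$ admits a proper birational morphism from a smooth integral $\kappa$-scheme.
\end{fact}

Write $k=\kappa(S)$, where $S$ is smooth and integral over $\kappa$, and let $e=\dim S$. After shrinking $S$, any finite diagram of varieties is the generic fibre of a diagram of separated $S$-schemes of finite type, called a \emph{model}. Two models agree after further shrinking. Applying Fact \ref{fact-res} to a model, we see that every integral variety admits a proper birational morphism from a regular integral variety. Also, a regular proper variety $X$ has a model $\mathcal X$ which is proper over $S$ and smooth over $\kappa$. Indeed, the singular locus of a proper model has closed image in $S$, and this image misses the generic point.

For a scheme $V$ of finite type over a field and $q\geq0$, let $R_q(V)$ be the Gersten complex. Its term in degree $r\geq0$ is the direct sum of the Quillen $K$-groups $K_r$ of the residue fields of the points of dimension $q+r$. The complex is covariant for proper morphisms. Let $A_{q,r}(V)$ be its $r$-th homology group, so that $A_{q,0}(V)=\CH_q(V)$. If $\mathcal V$ is a model of a variety $V$, then $A_{q,r}(V)$ is the direct limit of the groups $A_{q+e,r}(\mathcal V_{S'})$ over the non-empty open sets $S'\subseteq S$.

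\begin{fact}\label{fact-gysin}
(\cite{Rost}, \cite{Deg}; for $r=0$ see \cite[Chapter 6]{Ful}.) On separated $\kappa$-schemes of finite type, the groups $A_{q,r}$ have proper push-forwards, flat pull-backs, exterior products with Chow classes, and refined Gysin maps $i^!$ for regular closed embeddings $i$. The Gysin maps are functorial in $i$ and commute with the other three operations. If $i$ is a section of a smooth morphism $\pi$, then $i^!$ is left inverse to the pull-back along any base change of $\pi$.
\end{fact}

A regular variety need not be smooth over $k$, so its diagonal over $k$ need not be a regular embedding. Following Corti and Hanamura \cite{CoH}, we use the diagonal of a model over $\kappa$ instead.

\begin{lemma}\label{lem-corr}
There is an additive category $\M$ whose objects are the regular proper varieties, with disjoint union as direct sum, such that
\[\Hom_\M(X,Y)=\CH_{\dim X}(X\times Y)\]
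for connected $X$. Taking graphs is a functor to $\M$. For every variety $T$, the rule $X\mapsto A_{q,r}(T\times X)$ is an additive functor on $\M$ which sends graphs to push-forwards. When $T$ is regular, proper and connected, $q=\dim T$ and $r=0$, this functor is $\Hom_\M(T,-)$.
\end{lemma}

\begin{proof}
We may assume that $X$ is connected. Let $\alpha\in A_{q,r}(T\times X)$ and $\gamma\in\CH_{\dim X}(X\times Y)$. Represent them on models, with $\mathcal X,\mathcal Y$ proper over $S$ and smooth over $\kappa$. The exterior product $\alpha\times\gamma$ lives on
\[(\mathcal T\times_S\mathcal X)\times_\kappa(\mathcal X\times_S\mathcal Y).\]
The preimage in this scheme of the diagonal $\Delta_X:\mathcal X\to\mathcal X\times_\kappa\mathcal X$ is $\mathcal T\times_S\mathcal X\times_S\mathcal Y$. Let $\mathrm{pr}$ be its projection to $\mathcal T\times_S\mathcal Y$, which is proper, and put
\[\gamma_*\alpha:=\mathrm{pr}_*\,\Delta_X^!(\alpha\times\gamma).\]
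This commutes with shrinking $S$, so it defines an element of $A_{q,r}(T\times Y)$.

Define composition by $\delta\circ\gamma:=\delta_*\gamma$. By Fact \ref{fact-gysin}, both $\delta_*(\gamma_*\alpha)$ and $(\delta\circ\gamma)_*\alpha$ are the push-forward of $(\Delta_X\times\Delta_Y)^!(\alpha\times\gamma\times\delta)$. Hence they are equal, and in particular composition is associative. Finally, $\Delta_X^!(\alpha\times[\mathcal X])=\alpha$ and $\Delta_X^!([\mathcal X]\times\gamma)=\gamma$. Thus the graph of $g$ acts as $(1\times g)_*$, and the graph of the identity is a two-sided unit.
\end{proof}

In the same way, models give an intersection product on the Chow group of a regular proper variety, together with pull-backs and the projection formula.

\begin{definition}
For a regular proper variety $X$, let $N_i(X)$ be the quotient of $\CH_i(X)$ by the subgroup of those $\alpha$ such that $\deg(\alpha\cdot\eta)\in p\Z$ for all classes $\eta$ of codimension $i$. Degrees of $0$-cycles are taken over $k$.
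\end{definition}

\begin{lemma}\label{lem-N}
$N_i$ is an additive functor from $\M$ to finite-dimensional $\F_p$-vector spaces.
\end{lemma}

\begin{proof}
Let $\gamma:X\to Y$ be a morphism of $\M$. For a class $\eta$ of codimension $i$ on $Y$, let $\gamma^*\eta$ be the push-forward of $\Delta_Y^!(\gamma\times\eta)$ to $X$. For $\alpha\in\CH_i(X)$, the $0$-cycles $\gamma_*\alpha\cdot\eta$ and $\alpha\cdot\gamma^*\eta$ are both push-forwards of $(\Delta_X\times\Delta_Y)^!(\alpha\times\gamma\times\eta)$. They have the same degree, so $\gamma_*$ descends to $N_i$.

For finiteness, let $X$ be connected. By \cite[4.1, 4.2]{dJ} there is an alteration $\pi:Y\to X$ with $Y$ smooth and projective over a finite extension of $k$. We have $\deg(\pi^*\alpha\cdot\pi^*\eta)=\deg(\pi)\deg(\alpha\cdot\eta)$. On $Y$ the intersection pairing factors through $\ell$-adic cohomology, for $\ell\neq p$. So there is a number $b$ such that every $b\times b$ minor of the integer matrix $(\deg(\alpha\cdot\eta))_{\alpha,\eta}$ vanishes. These minors vanish modulo $p$ as well, whence $\dim N_i(X)<b$.
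\end{proof}

We now turn to descent.

\begin{definition}
A proper morphism $V'\to V$ is an \emph{envelope} if every point of $V$ is the image of a point with the same residue field. An augmented simplicial variety $X_\bullet\to V$ is a \emph{hyperenvelope} if $X_0\to V$ and all the maps $X_{n+1}\to(\mathrm{cosk}_n^VX_\bullet)_{n+1}$ are envelopes.

An \emph{abstract blow-up} consists of a proper morphism $V'\to V$ and a closed subscheme $Z\subseteq V$ such that the morphism is an isomorphism over $V\setminus Z$. We then write $Z'=V'\times_VZ$.
\end{definition}

Envelopes and hyperenvelopes are stable under base change. By resolution and Noetherian induction, every variety has an envelope which is regular.

\begin{fact}\label{fact-descent}
(\cite[\S1.4]{GS}, going back to \cite{Gil}.) If $X_\bullet\to V$ is a hyperenvelope, then the map $\mathrm{Tot}\,R_q(X_\bullet)\to R_q(V)$ is a quasi-isomorphism for all $q$.
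\end{fact}

The proof of the next lemma is that of \cite[Theorem 1]{GS}.

\begin{lemma}\label{lem-contract}
Let $X_\bullet\to X_{-1}$ be a hyperenvelope in which every $X_n$, $n\geq-1$, is regular and proper. Then the complex $\cdots\to X_1\to X_0\to X_{-1}\to0$ in $\M$, whose differential $d$ is the alternating sum of the face maps, is contractible.
\end{lemma}

\begin{proof}
We construct $h_n\in\Hom_\M(X_n,X_{n+1})$ with $dh_n+h_{n-1}d=1$, starting from $h_n=0$ for $n<-1$. Let $n\geq-1$ and suppose that $h_a$ has been found for $a<n$.

For any variety $T$, Fact \ref{fact-descent} applied to $T\times X_\bullet$ gives a spectral sequence
\[E^1_{a,r}=A_{q,r}(T\times X_a),\qquad a\geq-1,\ r\geq0,\]
converging to $0$. By Lemma \ref{lem-corr} the maps $h_a$ act on its rows, so $E^2_{a,r}=0$ for all $a<n$ and all $r$. Hence all differentials leaving $E_{n,0}$ vanish from the second page on. Those arriving there vanish too, because they start in rows $r<0$. Therefore $E^2_{n,0}=E^\infty_{n,0}=0$.

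Let $T$ run over the components of $X_n$, with $q=\dim T$. We find that the complex $\Hom_\M(X_n,X_\bullet)$ is exact in degree $n$. Its element $1-h_{n-1}d$ is a cycle, since $d-dh_{n-1}d=h_{n-2}dd=0$. So it has the form $dh_n$.
\end{proof}

\begin{lemma}\label{lem-euler}
Let $F$ be a contravariant additive functor from $\M$ to finite-dimensional $\F_p$-vector spaces. There is an isomorphism invariant $\chi_F(V)\in\Z$ of proper varieties such that $\chi_F(X)=\dim F(X)$ for regular $X$, and
\[\chi_F(V')-\chi_F(Z')=\chi_F(V)-\chi_F(Z)\]
for every abstract blow-up of a proper variety $V$.
\end{lemma}

\begin{proof}
Give the category of proper varieties the Grothendieck topology whose coverings are the finite families whose disjoint union is an envelope. Extend $F$ to a presheaf on this site by
\[G(V)=\varinjlim_{V\to X}F(X),\]
where the colimit runs over morphisms to regular proper varieties. If $V$ is regular, the identity is an initial such morphism, so $G(V)=F(V)$. Let $H^n(V)$ denote the cohomology of $V$ with coefficients in the sheaf associated with $G$.

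\begin{claim}\label{claim1}
If $X$ is regular, then $H^0(X)=F(X)$ and $H^n(X)=0$ for $n>0$.
\end{claim}

By Verdier's theorem \cite[V.7.4.1]{SGA}, $H^n(X)$ is the direct limit of the groups $H^n(G(X_\bullet))$ over the hypercoverings of $X$. Every object has a regular covering. So the usual construction of split hypercoverings, degree by degree, refines any hypercovering to one with regular terms. For such a hypercovering, Lemma \ref{lem-contract} shows that $F(X)\to F(X_\bullet)$ is a quasi-isomorphism. This proves the claim.

\begin{claim}\label{claim2}
Every abstract blow-up gives a long exact sequence
\[\cdots\to H^n(V)\to H^n(V')\oplus H^n(Z)\to H^n(Z')\to H^{n+1}(V)\to\cdots.\]
\end{claim}

Write $\Z(V)$ for the free abelian sheaf on $V$. It is enough to prove that
\[0\to\Z(Z')\to\Z(V')\oplus\Z(Z)\to\Z(V)\to0\]
is exact. The last map is onto because $V'\sqcup Z\to V$ is an envelope. Every object is covered by integral ones, so the rest can be checked for the free presheaves on an integral $T$. Two morphisms $T\to V'$ which do not factor through $Z'$ and which have the same composite to $V$ agree on a dense open set, hence are equal. Moreover this composite does not factor through $Z$. So an element of the kernel in the middle involves only morphisms to $Z'$ and to $Z$, and therefore comes from $Z'$. Injectivity on the left is clear. This proves the claim.

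Taking $V'=\emptyset$ and $Z=V_{\rm red}$ gives $H^n(V)=H^n(V_{\rm red})$. If $V$ is reduced and non-empty, let $V'$ be the disjoint union of resolutions of its irreducible components. This gives an abstract blow-up with
\begin{equation}\label{eq-square}
V'\text{ regular},\qquad \dim V'=\dim V,\qquad \dim Z,\ \dim Z'<\dim V.
\end{equation}
By Claims \ref{claim1} and \ref{claim2} and induction on the dimension, $\bigoplus_nH^n(V)$ is finite-dimensional. We put $\chi_F(V)=\sum_n(-1)^n\dim H^n(V)$. The two claims give the two required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-beta}]
Let $F_i$ be the dual of the functor $N_i$. For proper $V$ put $b(V)=\sum_i\chi_{F_i}(V)u^i$. We have $b(V)=b(V_{\rm red})$. By \eqref{eq-square} and induction, $b(V)$ is a polynomial of degree at most $\dim V$.

For an arbitrary variety $V$, choose an open embedding in a proper variety $\overline V$ and put
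\[\beta(V)=b(\overline V)-b(\overline V\setminus V).\]
Given two such embeddings, the scheme-theoretic closure of $V$ in their product maps to each of them by a proper morphism which is an isomorphism over $V$. By Lemma \ref{lem-euler}, $\beta(V)$ does not depend on the choice. It depends only on $V_{\rm red}$, and its degree is at most $\dim V$.

If $Z\subseteq V$ is closed and $W=V\setminus Z$, then $Z$ is open in $\overline V\setminus W$, with complement $\overline V\setminus V$. Hence
\[\beta(W)+\beta(Z)=b(\overline V)-b(\overline V\setminus W)+b(\overline V\setminus W)-b(\overline V\setminus V)=\beta(V),\]
which is (1). Since $\beta(\mathbb P^n_k)=1+u+\dots+u^n$, we also get (4).

We prove (2) and (3) by induction on the dimension. By resolution, $V_{\rm red}$ is a finite disjoint union of locally closed subvarieties $W$, each of which is a dense open subset of a regular, proper, connected variety $X$. By (1), it suffices to show that $\beta(W)$ is zero if $W$ is anisotropic and monic otherwise.

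Suppose that $W$ is anisotropic. On a regular variety, the greatest common divisor of the degrees of the closed points is unchanged by passing to a dense open subset \cite[Proposition 6.8]{GLL}. So $X$ is anisotropic. Every $0$-cycle on $X$ then has degree divisible by $p$, so all $N_i(X)$ vanish and $\beta(X)=0$. The boundary $X\setminus W$ is anisotropic of smaller dimension, so $\beta(X\setminus W)=0$ by induction. Thus $\beta(W)=0$.

Suppose that $W$ is isotropic, of dimension $n$. Pairing $[X]$ with a point of degree prime to $p$ shows that $N_n(X)=\F_p$. So $\beta(X)$ is monic of degree $n$. The polynomial $\beta(X\setminus W)$ has smaller degree, so $\beta(W)$ is monic.
\end{proof}

\noindent\emph{Remark:} By (1), $\beta$ extends to a finitely additive function on the constructible subsets of a variety. By (2), two constructible subsets with the same $k^s$-points have the same value.

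\section{Differential fields of positive characteristic}\label{sec3}

We now use $\beta$ to measure sets defined by differential equations and inequations. In positive characteristic the inverse of a differential rational bijection need not be rational, so we make this part of the definition.

\begin{definition}
Let $K\subseteq L$ be differential fields, and let $X\subseteq L^n$ be quantifier-free definable over $K$. A map $f:X\to L^m$ is \emph{piecewise rational} over $K$ if $X$ has a finite partition into sets, quantifier-free definable over $K$, on each of which $f=P/Q$. Here $P$ is a tuple of differential polynomials over $K$, and $Q$ is a differential polynomial over $K$ with no zero on that piece. A bijection $f:X\to Y$ is \emph{piecewise birational} if $f$ and $f^{-1}$ are piecewise rational.
\end{definition}

Let $K$ be a differential field which is finitely generated over $\kappa=\overline{\F}_p$ as a field. Put $k=K^p$ and $D=[K:k]$. Then $D$ is finite, $k$ is finitely generated over $\kappa$, and $\partial$ is $k$-linear. As $K/k$ is purely inseparable,
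\[L:=K\otimes_kk^s\]
is a field, namely the separable closure of $K$. It carries the derivation $\partial\otimes1$.

Fix a basis of $K$ over $k$, and use it to identify $L^n$ with $(k^s)^{nD}$. Addition, multiplication and $\partial$ become polynomial maps over $k$. Therefore every set $X\subseteq L^n$ which is quantifier-free definable over $K$ is the set of $k^s$-points of a constructible subset $\tilde X\subseteq\A_k^{nD}$. Points of $X\cap K^n$ correspond to $k$-points. By the last remark,
\[\beta_K(X):=\beta(\tilde X)\]
depends only on $X$.

\begin{example}\label{ex}
Let $K=\kappa(t)$ with $\partial=d/dt$. The sets $X=\{x:x\neq0\}$ and $Y=\{(x,y):xy=1\}$ are in piecewise birational bijection. Their defining formulas give $\tilde X=\A^p\setminus\{0\}$ and $\tilde Y\cong\A^p\setminus H$, where $H$ is the hypersurface $\sum_{i<p}t^{pi}x_i^p=0$. Geometrically $H$ is a multiple hyperplane. If we specialise to $\F_q$, then $\tilde X$ has $q^p-1$ points and $\tilde Y$ has $q^p-q^{p-1}$ points. But the origin is the only $k^s$-point of $H$, so $\beta(H)=1$ and $\beta_K(X)=\beta_K(Y)=u^p-1$.
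\end{example}

\begin{theorem}\label{thm-p}
Let $K$ and $L$ be as above. On the sets which are quantifier-free definable over $K$, the function $\beta_K$ is finitely additive and is invariant under piecewise birational bijections over $K$. If $X$ has a point with coordinates in $K$, then $\beta_K(X)\neq0$.
\end{theorem}

\begin{proof}
Additivity and the last assertion follow from Theorem \ref{thm-beta}. Let $f:X\to Y$ be piecewise birational, with inverse $g$.

Consider a piece on which $f=P/Q$. In our coordinates, multiplication by $Q(x)$ is a $D\times D$ matrix whose entries are polynomials over $k$. Since $L$ is a field, its determinant is non-zero at every $k^s$-point of the piece. By Cramer's rule, $f$ is given on these points by a $k$-morphism defined on the open set where the determinant is non-zero.

Hence there are finitely many pairwise disjoint locally closed subvarieties $A_i$, whose $k^s$-points together form $X$, and $k$-morphisms $f_i$ from $A_i$ to affine space which induce $f$. In the same way we obtain $B_j$ and $g_j$ for $Y$ and $g$. Define locally closed subschemes by
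\begin{align*}
A_{ij}&=\{a\in A_i: f_i(a)\in B_j\text{ and }g_j(f_i(a))=a\},\\
B_{ij}&=\{b\in B_j: g_j(b)\in A_i\text{ and }f_i(g_j(b))=b\}.
\end{align*}
On points with values in any $k$-scheme, $f_i$ and $g_j$ are mutually inverse maps between $A_{ij}$ and $B_{ij}$. So $A_{ij}\cong B_{ij}$. The $A_{ij}$ are pairwise disjoint, because the $A_i$ are and the $B_j$ are. Their $k^s$-points together form $X$, because $g\circ f$ is the identity. The same holds for the $B_{ij}$ and $Y$. We conclude that
\[\beta_K(X)=\sum_{i,j}\beta(A_{ij})=\sum_{i,j}\beta(B_{ij})=\beta_K(Y).\qedhere\]
\end{proof}

The case $\partial=0$ already gives a statement about pure fields.

\begin{corollary}\label{cor-scf}
Let $E$ be a separably closed field of characteristic $p$, with the zero derivation. No quantifier-free definable set in $E$ is in piecewise birational bijection with a proper subset of itself.
\end{corollary}

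\begin{proof}
The assertion is a family of first-order sentences. The theory of $E$ is determined by $p$ and the degree of imperfection \cite{Ers}. Infinite degree is realised by an ultraproduct of fields of finite degree. So we may assume that $E=\kappa(t_1,\dots,t_e)^s$.

Suppose that $f:X\to Y$ is piecewise birational, $Y\subseteq X$ and $z\in X\setminus Y$. All these data are defined over a finite separable extension $K$ of $\kappa(t_1,\dots,t_e)$, and $E=K^s$. By Theorem \ref{thm-p}, $\beta_K(X\setminus Y)=\beta_K(X)-\beta_K(Y)=0$. This is impossible, since $z$ has coordinates in $K$.
\end{proof}

\noindent\emph{Remark:} The condition on the inverse cannot be dropped, as the Frobenius map of an imperfect field shows.

\section{The pigeonhole principle in characteristic zero}\label{sec4}

In this section $\U$ is a model of $\DCF$ and $C$ is its field of constants. We use the following standard properties.

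\begin{fact}\label{fact-dcf}
(See \cite{Mar}.) The theory $\DCF$ eliminates quantifiers, and every differential field of characteristic $0$ embeds in one of its models. The definable closure of a set is the differential field it generates.
\end{fact}

By compactness, every definable map in $\U$ is piecewise rational. Hence every definable bijection is piecewise birational. This is why the extra condition of Section \ref{sec3} disappears in characteristic $0$.

\subsection{Injective definable maps}

\begin{lemma}\label{lem-transfer}
Let $\theta(w)$ be a universal formula without parameters which has a solution in $\U$. Then for all sufficiently large primes $p$ there are a differential field $K$, finitely generated over $\overline{\F}_p$ as a field, and a tuple $b$ in $K$, such that $\theta(b)$ holds in every differential field extension of $K$.
\end{lemma}

\begin{proof}
Let $\psi(w)$ be a quantifier-free formula equivalent to $\theta(w)$ modulo $\DCF$. The sentence $\forall w\,(\psi(w)\to\theta(w))$ is universal, so it holds in every differential field of characteristic $0$. By compactness it holds in every differential field of sufficiently large characteristic. It remains to solve $\psi$ in a suitable $K$.

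Write $\psi$ as a Boolean combination of equations $P_j(w)=0$, where the $P_j$ are differential polynomials over $\Z$ of order at most $h$, with $h\geq1$. Let $a$ be a solution in $\U$, and put
\[K_0=\Q(a,\partial a,\dots,\partial^ha).\]
The restriction of $\partial$ to $\Q(a,\dots,\partial^{h-1}a)$ takes values in $K_0$. As the characteristic is $0$, it extends to a derivation from $K_0$ to itself. For this derivation $a$ has the same first $h$ derivatives as before, so it still satisfies $\psi$.

Choose a finitely generated subring of $K_0$, with fraction field $K_0$, which contains $a$ and the inverses of those $P_j(a)$ that are non-zero. After inverting a common denominator of the derivatives of its generators, it is closed under $\partial$. After inverting one more element, it is smooth over $\Z$. Call the resulting differential ring $R$.

For all but finitely many $p$, the ring $R\otimes\overline{\F}_p$ is non-zero. It is smooth over $\overline{\F}_p$, so it is a finite product of domains. A derivation kills idempotents, so $\partial\otimes1$ preserves each factor. Let $K$ be the fraction field of one factor, and let $b$ be the image of $a$. Each $P_j(a)$ is zero or a unit of $R$, so $P_j(b)=0$ if and only if $P_j(a)=0$. Thus $b$ satisfies $\psi$.
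\end{proof}

\begin{theorem}\label{thm-main}
Let $X\subseteq\U^n$ be definable. Every injective definable map $f:X\to X$ is surjective.
\end{theorem}

\begin{proof}
Suppose not. Let $Y=f(X)$ and pick $z\in X\setminus Y$. Fix quantifier-free formulas for $X$ and $Y$, and piecewise rational presentations of $f$ and of $f^{-1}:Y\to X$. Replace their parameters, and the point $z$, by a tuple of variables $w$. Let $\theta(w)$ express the following:
\begin{itemize}
\item the given pieces partition $X$ and $Y$, and each denominator has no zero on its piece;
\item the two presentations define mutually inverse maps between $X$ and $Y$;
\item $Y\subseteq X$ and $z\in X\setminus Y$.
\end{itemize}
This is a universal formula, since the value $y$ of $P(x)/Q(x)$ can be introduced by $\forall y\,(Q(x)y=P(x)\to\cdots)$. It has a solution in $\U$.

Take $K$ and $b$ from Lemma \ref{lem-transfer}, and let $L=K^s$. With the parameters $b$, our formulas define sets $Y_L\subseteq X_L\subseteq L^n$ and a piecewise birational bijection between them over $K$. By Theorem \ref{thm-p},
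\[\beta_K(X_L\setminus Y_L)=\beta_K(X_L)-\beta_K(Y_L)=0.\]
But $X_L\setminus Y_L$ has a point with coordinates in $K$. This contradicts the last assertion of Theorem \ref{thm-p}.
\end{proof}

\begin{corollary}
An injective differential polynomial map from a Kolchin closed subset of $\U^n$ to itself is bijective. If each of two definable sets admits a definable injection into the other, then both injections are bijections.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm-main} to the map, and to the two composites of the injections.
\end{proof}

\noindent\emph{Remark:} Since $\DCF$ eliminates imaginaries \cite{Mar}, these statements also hold for interpretable sets.

\subsection{The Grothendieck ring}

Recall from \cite{KS} that $K_0(\U)$ is generated by the classes $[X]$ of definable sets up to definable bijection. Addition is given by disjoint union and multiplication by Cartesian product. We have $[X]=[Y]$ if and only if there is a definable bijection $X\sqcup W\to Y\sqcup W$ for some definable set $W$.

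\begin{corollary}
The classes of the non-empty definable sets are the strictly positive elements of a partial ring ordering of $K_0(\U)$.
\end{corollary}

\begin{proof}
These classes are closed under sums and products. If $[X]=0$, then there is a definable bijection $X\sqcup W\to W$ for some $W$, and Theorem \ref{thm-main} forces $X=\emptyset$.
\end{proof}

Letting $p$ vary gives more.

\begin{theorem}\label{thm-indep}
The classes $[\U]$ and $[C]$ are algebraically independent over $\Z$ in $K_0(\U)$.
\end{theorem}

\begin{proof}
Suppose that $\sum_{a,b}m_{ab}[\U]^a[C]^b=0$, with $m_{ab}\in\Z$. Let $X$ be the disjoint union of $m_{ab}$ copies of $\U^a\times C^b$ over the pairs with $m_{ab}>0$. Let $Y$ be the disjoint union of $-m_{ab}$ copies over the pairs with $m_{ab}<0$. There is a definable bijection $X\sqcup W\to Y\sqcup W$ for some $W$. As in the proof of Theorem \ref{thm-main}, this is expressed by a universal formula in the parameters. We add a variable $t$ and the condition $\partial t=1$, and apply Lemma \ref{lem-transfer} with $p$ larger than every exponent $b$ that occurs.

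Let $K$ be the resulting field, $k=K^p$ and $L=K^s$. Let $C_K$ and $C_L$ be the constants of $K$ and $L$. Put $c=[C_K:k]$ and $d=[K:C_K]$. Since $\partial t=1$, we have $d\geq p$. In coordinates over $k$, the set $L^a\times C_L^b$ is the set of $k^s$-points of a linear space of dimension $c(ad+b)$. By Theorem \ref{thm-p} and Theorem \ref{thm-beta}(4), after cancelling the contribution of $W$,
\[\sum_{a,b}m_{ab}\,u^{c(ad+b)}=0.\]
The exponents are distinct because $0\leq b<d$. So all $m_{ab}$ are zero.
\end{proof}

\subsection{Further remarks}

\begin{enumerate}
\item Section \ref{sec3} is unchanged if $K$ carries several derivations. For several \emph{commuting} derivations, the one step which fails is the construction of $K_0$ in Lemma \ref{lem-transfer}, as the extended derivations need not commute. The rest of the proof gives the following. Let $f:X\to X$ be an injective definable map in a differentially closed field of characteristic $0$ with several commuting derivations. Suppose that $f$ is defined over a differential subfield $K_0$ which is finitely generated as a field. Then $f(X)$ contains every point of $X$ with coordinates in $K_0$. We do not know whether $f$ must be surjective.

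\item The polynomial $\beta$ is additive but not multiplicative. Let $p$ be odd and let $E$ be an elliptic curve over $k$. The two axes and the diagonal of $E\times E$ have an intersection matrix of determinant $2$, so $\dim N_1(E\times E)\geq3$, whereas $\beta(E)^2=1+2u+u^2$. Our method therefore does not decide whether $K_0(\U)$ has a ring homomorphism to a totally ordered ring which is positive on all non-empty sets.

\item Resolution enters only through Theorem \ref{thm-beta}. Alterations cannot replace it in our proof, because their degrees may be divisible by $p$. It would be interesting to have a construction of $\beta$, or a proof of Theorem \ref{thm-main}, which avoids it.
\end{enumerate}

\end{document}
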